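\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Almost Auerbach and Auerbach bases]{Almost Auerbach bases in Banach spaces and a separable space without an Auerbach basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\eps_n)$ be positive numbers with $\sum\eps_n^p=\infty$ for some $p>1$. We prove that every infinite-dimensional separable Banach space has a non-strong Markushevich basis such that $\|x_n\|\,\|x_n^*\|\le1+\eps_n$ for all large $n$. The previously known exponent was $p=2$, and the statement fails for summable sequences. If $p=3/2$, the estimate can be achieved for every $n$. We also construct an equivalent norm on $\ell^2$ which admits no Auerbach basis. This answers in the negative the question whether every separable Banach space has such a basis.
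\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main definitions}
All spaces in this paper are real. Let $X$ be an infinite-dimensional separable Banach space. A system $\{(x_n,x_n^*)\}\subset X\times X^*$ is \emph{biorthogonal} if $x_n^*(x_m)=\delta_{nm}$. It is \emph{complete} if the vectors $x_n$ span a dense subspace, and \emph{total} if the functionals $x_n^*$ separate points. A complete total biorthogonal system is a \emph{Markushevich basis}, or \emph{M-basis}. An M-basis is \emph{strong} if each $x\in X$ belongs to $\overline{\spn}\{x_n^*(x)x_n\}$. Every permutation of a Schauder basis is strong, so a non-strong M-basis cannot be reordered into a Schauder basis.

An M-basis is \emph{$(1+\eps_n)$-bounded} if
\begin{equation}\label{bound}
\|x_n\|\cdot\|x_n^*\|\le 1+\eps_n
\end{equation}
for all $n$. It is an \emph{Auerbach basis} if $\|x_n\|=\|x_n^*\|=1$ for all $n$. Finite-dimensional spaces have such bases by Auerbach's lemma. Whether all separable spaces have them is an old question, which goes back to Banach's book; see \cite{Bog13,GMZ16,Pel76}.

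Ovsepian and Pe\l czy\'nski \cite{OP75} constructed in every $X$ an M-basis with $\sup\|x_n\|\,\|x_n^*\|<\infty$. Pe\l czy\'nski \cite{Pel76} obtained \eqref{bound} for any constant sequence $\eps_n=\eps>0$, and Vershynin \cite{Ver99} obtained it whenever $\sum\eps_n^2=\infty$.

\subsection{Formulations of the results}
In a Hilbert space the situation is well understood. If $\sum\eps_n<\infty$, then every normalized $(1+\eps_n)$-bounded M-basis of $\ell^2$ is a Riesz basis, and hence is strong \cite{RWZ24}. If $\sum\eps_n=\infty$, then $\ell^2$ has a non-strong $(1+\eps_n)$-bounded M-basis, by a theorem of Tselishchev \cite{Tse24}. For an arbitrary $X$, improving a result of \cite{RWZ24}, he showed that under Vershynin's condition $\sum\eps_n^2=\infty$ there is a $(1+\eps_n)$-bounded M-basis which is not a Schauder basis in any order.

Our first result replaces the exponent $2$ by any exponent greater than $1$ and gives a non-strong basis in every space.

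\begin{theorem}\label{main}
Let $(\eps_n)$ be positive numbers such that $\sum\eps_n^p=\infty$ for some $p>1$. Then every infinite-dimensional separable Banach space has a non-strong M-basis which satisfies \eqref{bound} for all sufficiently large $n$.
\end{theorem}

In particular, this basis is $(1+C\eps_n)$-bounded for some $C$. For $\eps_n=n^{-\beta}$ the theorem covers all $\beta<1$, while the earlier results required $\beta\le1/2$. For $\beta>1$ it fails in $\ell^2$ by \cite{RWZ24}, so the critical exponent is exactly $1$.

In two cases no exceptional indices are needed.

\begin{theorem}\label{all}
Let $X$ be an infinite-dimensional separable Banach space and let $\eps_n\ge0$. Suppose that either
\begin{enumerate}
\item[(a)] $\sum\eps_n^{3/2}=\infty$, or
\item[(b)] $\sum\eps_n=\infty$ and $X$ contains the spaces $\ell^1_N$ uniformly.
\end{enumerate}
Then $X$ has a non-strong $(1+\eps_n)$-bounded M-basis.
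\end{theorem}

Case (a) contains both Vershynin's theorem and the result of \cite{Tse24} for Banach spaces stated above. Case (b) applies, for example, to $C([0,1])$ and $L^1$.

Finally, for $\eps_n=0$ even completeness may be impossible.

\begin{theorem}\label{noAuerbach}
For every $\delta>0$ there is a norm on $\ell^2$, $(1+\delta)$-equivalent to the usual one, for which no biorthogonal system with $\|x_n\|=\|x_n^*\|=1$ is complete. In particular, there is a separable Banach space without an Auerbach basis.
\end{theorem}

Theorem~\ref{noAuerbach} also refutes the positive answer claimed in the preprint \cite{Gill13}.

These results stop short of the statement that $\sum\eps_n=\infty$ gives \eqref{bound} for all $n$ in every space. We do not know whether Theorem~\ref{main} holds with $p=1$, nor whether its finitely many exceptions can be removed when $p<3/2$.

The idea of spreading one vector over a large Dvoretzky block comes from \cite{Pel76,Ver99}. The new point is to approximate the vector instead of including it exactly, and to show that only finitely many directions obstruct this. As in \cite{Tse24}, the basis fails to be strong because a vector and a functional have disjointly supported coefficients. The norm in Theorem~\ref{noAuerbach} is built from a Friedrichs model operator, whose embedded eigenvalue disappears under a small coupling.

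\section{Proof of Theorem 1}

In this section and the next one we assume, as we may, that $\eps_n\le1$. Euclidean norms are denoted by $|\cdot|$. For $E\subset Z$ and $G\subset Z^*$, the annihilators are $E^\perp\subset Z^*$ and $G_\perp\subset Z$. We use two classical facts.

\emph{Helly's lemma.} If $M\subset Z^*$ is finite-dimensional, $\ell\in M^*$ and $\gamma>0$, then there is $z\in Z$ with $\|z\|\le(1+\gamma)\|\ell\|$ and $f(z)=\ell(f)$ for all $f\in M$.

\emph{The Krein--Krasnoselskii--Milman theorem} \cite[Lemma 2.c.8]{LT77}. If $E,M$ are subspaces of a normed space, $E$ is finite-dimensional and $\dim M>\dim E$, then some $x\in M$ satisfies $\|x\|=\dist(x,E)=1$.

\subsection{Reduction to an approximation step}
Let $Z$ be an infinite-dimensional Banach space. We call a finite-dimensional subspace $G_0\subset Z^*$ \emph{admissible for $Z$} if the following holds. For all finite-dimensional subspaces $E\subset Z$ and $G_0\subset G\subset Z^*$, every $v\in G_\perp$, every $\delta>0$ and every finite $J\subset\mathbb N$, there are a finite set $I\subset\mathbb N\setminus J$ and a biorthogonal system $\{(z_i,z_i^*)\}_{i\in I}$ such that
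\begin{equation}\label{step}
z_i\in G_\perp,\qquad z_i^*\in E^\perp,\qquad \|z_i\|\cdot\|z_i^*\|<1+\eps_i,
\end{equation}
and $\dist(v,\spn\{z_i\}_{i\in I})<\delta$.

\begin{proposition}\label{assembly}
Let $X$ be separable and infinite-dimensional. Suppose that $\Xi\subset X^{**}$ is admissible for $X^*$ and that $G_0$ is admissible for the space $X+\Xi\subset X^{**}$. If all $\eps_n$ are positive, then $X$ has a non-strong M-basis satisfying \eqref{bound} for all large $n$. If $\Xi$ and $G_0$ are both zero, then \eqref{bound} can be achieved for all $n$, and the numbers $\eps_n$ may vanish.
\end{proposition}

\begin{proof}
For a finite biorthogonal system indexed by $J$, let $E_J$ and $E_J^*$ be the spans of its vectors and of its functionals, and put $P_Jx=\sum_{n\in J}x_n^*(x)x_n$.

We start with a system indexed by a finite set $J_0$ such that
$$
\Xi\cap X\subset E_{J_0},\qquad G_0|_X\subset E_{J_0}^*.
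$$
To obtain it, take a basis of $\Xi\cap X$, biorthogonal functionals and the associated projection $P$. Then add a basis of $(I-P^*)(G_0|_X)$ together with biorthogonal vectors from $\ker P$. Only these pairs may violate \eqref{bound}. If $\Xi$ and $G_0$ are zero, then $J_0$ is empty.

Since $(E_{J_0}+\Xi)\cap X=E_{J_0}$, each $x\in X\setminus E_{J_0}$ has $g(x)\ne0$ for some $g\in(E_{J_0}+\Xi)_\perp\subset X^*$. By separability, there is a sequence $(g_m)$ in $(E_{J_0}+\Xi)_\perp$ whose common kernel is $E_{J_0}$. Let $(v_m)$ be dense in $X$. We repeat each term of both sequences infinitely often. Fix also $e\in\ker P_{J_0}$ and $e^*\in X^*$ with $e^*(e)=1$.

At stage $m$ we make three extensions. Each time $J$ denotes the current index set. All new functionals will annihilate $\Xi$.

1. Use admissibility in $Z=X+\Xi$ with
$$
E=E_J+\Xi+\R e,\qquad G=\{f\in Z^*: f|_X\in E_J^*\},\qquad v=v_m-P_Jv_m
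$$
and $\delta=1/m$. Here $G_\perp=\ker P_J\subset X$. By Helly's lemma we may replace each $z_i^*$ by an element of $X^*$ which has the same action on $E+\spn\{z_i\}\subset X^{**}$, keeping \eqref{step}. After adding these pairs, $v_m$ is within $1/m$ of the span of the vectors. The new functionals vanish at $e$.

2. Use admissibility in $Z=X^*$ with
$$
E=E_J^*+\R e^*,\qquad G=E_J+\Xi,\qquad v=g_m-\sum_{n\in J}g_m(x_n)x_n^*
$$
and $\delta=1/m$. The terms with $n\in J_0$ vanish, so $v\in G_\perp$. We obtain new functionals, and Helly's lemma lets us take their biorthogonal vectors in $X$. After adding these pairs, $g_m$ is within $1/m$ of the span of the functionals. The new vectors lie in $\ker e^*$.

3. Let $n$ be the least unused index. By the Krein--Krasnoselskii--Milman theorem there is $x_n\in\ker P_J\cap\ker e^*$ with $\|x_n\|=\dist(x_n,E_J+\Xi)=1$. Take a norm-one functional on $X+\Xi$ which vanishes on $E_J+\Xi$ and equals $1$ at $x_n$. If $\Xi=\{0\}$, this is $x_n^*$. Otherwise $\eps_n>0$, and we pass to $X^*$ by Helly's lemma.

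The resulting system is indexed by all of $\mathbb N$ and is complete. If all $x_n^*$ vanish at $x$, then so do all $g_m$. Hence $x\in E_{J_0}$, and therefore $x=0$. Finally, $x_n^*(e)\,e^*(x_n)=0$ for every $n$, while $e^*(e)=1$. Thus $e\notin\overline{\spn}\{x_n^*(e)x_n\}$.
\end{proof}

Theorem~\ref{main} now follows from the next statement, which occupies the rest of this section.

\begin{proposition}\label{key}
If $\sum\eps_n^p=\infty$ for some $p>1$, then every infinite-dimensional Banach space $Z$ has an admissible subspace.
\end{proposition}

\subsection{Euclidean blocks}
The following lemma is a standard consequence of the theorems of Dvoretzky and Milman.

\begin{lemma}\label{type}
There is a norm $\nu$ on $Z\oplus\R$ with $\nu(w,r)=\nu(w,-r)$, $\nu(w,0)=\|w\|$ and $\nu(0,1)=1$ which has the following property. For every finite-dimensional $F\subset Z$, closed finite-codimensional $Y\subset Z$, $N\in\mathbb N$ and $\gamma>0$, there is a linear map $T:\ell^2_N\to Y$ such that
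\begin{equation}\label{T}
(1+\gamma)^{-1}\nu(w,|h|)\le\|w+Th\|\le(1+\gamma)\nu(w,|h|),\qquad w\in F,\ h\in\ell^2_N.
\end{equation}
Moreover, $\nu(w,r)\ge\max(\|w\|,|r|)$, and $\nu(w,r)$ is non-decreasing in $|r|$.
\end{lemma}

\begin{proof}
Fix $\alpha=(F,Y,N,\gamma)$. Dvoretzky's theorem gives an almost isometric embedding $T$ of a Euclidean space of arbitrarily large dimension into $Y$. By Milman's theorem, a function with a given Lipschitz constant on a Euclidean sphere of large enough dimension is almost constant on the sphere of a subspace of prescribed dimension; see \cite{MS86} for both results. Apply it successively to the functions $h\mapsto\|w+rTh\|$, where $(w,r)$ runs over a finite net in the unit sphere of $F\oplus_1\R$. We get $T_\alpha:\ell^2_N\to Y$ with $|h|\le\|T_\alpha h\|\le(1+\gamma)|h|$ and
$$
\bigl|\,\|w+rT_\alpha h\|-\|w+rT_\alpha h'\|\,\bigr|\le\gamma(\|w\|+|r|)
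$$
for $w\in F$ and unit vectors $h,h'$.

Direct the quadruples $\alpha$ by increasing $F,N$ and decreasing $Y,\gamma$. Put $\nu(w,r)=\lim_\alpha\|w+rT_\alpha e_1\|$ along an ultrafilter containing all tails. This is a seminorm with the three stated identities. The last assertion of the lemma follows from convexity and symmetry. By equicontinuity the convergence is uniform on compact sets, so a restriction of a suitable $T_\alpha$ satisfies \eqref{T}.
\end{proof}

Choose $\eta>0$ with $1+4\eta<p$. If $\#\{n:\eps_n\ge4/L\}$ were $O(L^{1+4\eta})$ as $L\to\infty$, then $\sum\eps_n^p$ would converge. Hence there are numbers $2\le L_k\to\infty$ and disjoint finite sets $I_k\subset\mathbb N$ such that
\begin{equation}\label{scales}
\#I_k\ge L_k^{1+4\eta},\qquad \eps_i\ge4/L_k\quad(i\in I_k).
\end{equation}
Let $\|\cdot\|_k$ be the norm on $Z$ with the unit ball $\{w:\nu(w,1)\le1+1/L_k\}$. We use the same symbol for its dual norm. Clearly, $\|w\|/2\le\|w\|_k\le L_k\|w\|$. Also,
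\begin{equation}\label{dual}
|r|+|f(w)|/L_k\le(1+1/L_k)\,\nu(w,r)\qquad\text{if }\|f\|_k\le1.
\end{equation}
It suffices to check this for $r=1$. If $\|w\|_k\le1$, use $\nu(w,1)\ge1$. If $s=\|w\|_k>1$, then $\nu(w/s,1)=1+1/L_k$, and convexity gives $\nu(w,1)\ge1+s/L_k$.

\begin{lemma}\label{blocks}
Let $E\subset Z$ and $G\subset Z^*$ be finite-dimensional, and let $k_1,\dots,k_r$ be distinct. Suppose that $w_a\in G_\perp$ and $f_a\in E^\perp$ satisfy
$$
f_a(w_b)=\delta_{ab},\qquad \|w_a\|_{k_a}\|f_a\|_{k_a}\le L_{k_a}^{4\eta}\qquad(1\le a,b\le r).
$$
Then there is a biorthogonal system, indexed by $\bigcup_aI_{k_a}$ and satisfying \eqref{step}, whose span contains all the $w_a$.
\end{lemma}

\begin{proof}
Rescale the pairs so that $\|f_a\|_{k_a}=1$. We treat $a=1,\dots,r$ in turn and write $L=L_{k_a}$, $N=\#I_{k_a}$. Let $F$ be spanned by $E$, all the $w_b$ and the vectors already constructed. Let $Y$ consist of the elements of $G_\perp$ annihilated by all the $f_b$ and by the functionals already constructed. Take $T$ from Lemma~\ref{type} with a small $\gamma$.

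Index the unit vectors $e_i$ of $\ell^2_N$ by $I_{k_a}$, and let $h_i=e_i-N^{-1}\sum_le_l$. Then $|h_i|\le1$, $\sum h_i=0$ and $\langle h_i,h_l\rangle=\delta_{il}-1/N$. Define
$$
z_i=Th_i+\frac LN\,w_a,\qquad z_i^*(w+Th)=\langle h,h_i\rangle+\frac{f_a(w)}L\quad(w\in F),
$$
and extend $z_i^*$ to $Z$ with the same norm. We have $z_i^*(z_l)=\delta_{il}$ and $\sum z_i=Lw_a$.

On $F$ each new functional equals $f_a/L$. It therefore vanishes on $E$, on $w_b$ for $b\ne a$, and on the earlier vectors. The earlier functionals vanish on $Y$ and at $w_a$, and hence on the new vectors.

By \eqref{scales}, $\|Lw_a/N\|_{k_a}\le1$. Thus \eqref{T} and \eqref{dual} bound both $\|z_i\|$ and $\|z_i^*\|$ by $(1+\gamma)(1+1/L)$. For small $\gamma$ the product is less than $1+4/L\le1+\eps_i$.
\end{proof}

\subsection{The growth of determinants}
We now compare the norms $\|\cdot\|_k$ with the original norm. Put
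$$
V_k(m)=\sup\bigl\{|\det(f_a(y_b))_{a,b=1}^m| : \|y_b\|\le1,\ \|f_a\|_k\le1\bigr\}.
$$
Then $c_m\le V_k(m)\le m!\,L_k^m$, where $c_m>0$ does not depend on $k$. Passing to a subsequence of the indices $k$, we may assume that all the limits
$$
\pi_m=\lim_{k\to\infty}\frac{\log V_k(m)}{\log L_k}\in[0,m]
$$
exist. Let $\lambda=\limsup_{m\to\infty}\pi_m/m\in[0,1]$.

\begin{lemma}\label{det}
The following statements hold.
\begin{enumerate}
\item[(i)] For each $n$ and all sufficiently large $k$, whenever $E\subset Z$ and $G\subset Z^*$ have dimensions at most $n$, there are $y\in G_\perp$ and $f\in E^\perp$ with $\|y\|\le1$, $\|f\|_k\le1$ and $f(y)\ge L_k^{\lambda-\eta}$.
\item[(ii)] There is $j$ such that, for all sufficiently large $k$, the inequality $\|y\|_k\le L_k^{\lambda+\eta/2}\|y\|$ holds on a closed subspace $Y_k$ of codimension at most $j$.
\item[(iii)] There is a finite-dimensional $G_0\subset Z^*$ such that, for every finite-dimensional $G\supset G_0$ and every $\varphi\in Z^*\setminus G$,
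$$
\limsup_{k\to\infty}\ \sup\{\varphi(w): w\in G_\perp,\ \|w\|_k\le L_k^{\lambda+\eta}\}=\infty.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that the conclusion fails for some $k$, $E$ and $G$. Auerbach's lemma gives a projection of $Z$ onto $G_\perp$ and a projection of $(Z^*,\|\cdot\|_k)$ onto $E^\perp$, both of norm at most $2n+1$. Denote the images of $y$ and $f$ by $y'$ and $f'$. Each matrix in the definition of $V_k(m)$ is the sum of two matrices. The first is $(f_a'(y_b'))$, whose entries are at most $C_nL_k^{\lambda-\eta}$ in absolute value. The second has rank at most $2n$ and entries at most $C_nL_k$ in absolute value.

Expand the determinant by linearity in the rows. The terms with more than $2n$ rows from the second matrix vanish. Hence, for $m>2n$,
$$
V_k(m)\le C_{m,n}L_k^{2n+(m-2n)(\lambda-\eta)}.
$$
If this happened for infinitely many $k$, we would get $\lambda\le\lambda-\eta$.

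(ii) Choose $m$ with $\pi_m<m(\lambda+\eta/2)$ and put $j=m-1$. If $Y_k$ does not exist, we can choose successively $y_a$ and $f_a$, $a=1,\dots,m$, so that
$$
\|y_a\|=\|f_a\|_k=1,\qquad f_a(y_a)>L_k^{\lambda+\eta/2},\qquad f_a(y_b)=0\quad(a<b).
$$
Then $V_k(m)>L_k^{m(\lambda+\eta/2)}$, which is impossible for large $k$.

(iii) Suppose that no $G_0$ works. By induction we find finite-dimensional spaces $G_1\subset G_2\subset\dots$, functionals $\varphi_a\in G_{a+1}\setminus G_a$ and constants $C_a$ such that
$$
|\varphi_a(w)|\le C_aL_k^{-\lambda-\eta}\|w\|_k\qquad\text{for all $k$ and all }w\in(G_a)_\perp.
$$
Choose $y_a\in(G_a)_\perp$ with $\varphi_a(y_a)=1$. Extend the restriction of $\varphi_a$ to $(G_a)_\perp$ to a functional $f_{a,k}$ with $\|f_{a,k}\|_k\le C_aL_k^{-\lambda-\eta}$. For $b\ge a$ we have $f_{a,k}(y_b)=\varphi_a(y_b)=\delta_{ab}$, so the matrix $(f_{a,k}(y_b))_{a,b\le m}$ has determinant $1$. The vectors $y_b$ do not depend on $k$. Therefore $\pi_m\ge m(\lambda+\eta)$ for every $m$, a contradiction.
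\end{proof}

\subsection{The approximation}
We prove that the subspace $G_0$ from Lemma~\ref{det} is admissible. Fix $E,G,v,\delta,J$ as in the definition, and fix a large number $k_0$. Put
$$
Y=G_\perp,\qquad A_k=\{w\in Y:\|w\|_k\le L_k^{\lambda+\eta}\}.
$$
We claim that there are $r\le j+2$ distinct indices $k_a\ge k_0$ and vectors $v_a\in A_{k_a}$ such that
\begin{equation}\label{decomp}
\Big\|v-\sum_{a=1}^rv_a\Big\|<\delta/2.
\end{equation}

Auerbach's lemma, applied to $Y/(Y\cap Y_k)$, gives functionals $\psi_{k,1},\dots,\psi_{k,j}$ in the unit ball of $Y^*$ with
$$
\dist(y,Y\cap Y_k)\le\sum_{a=1}^j|\psi_{k,a}(y)|,\qquad y\in Y.
$$
Let $(\psi_1,\dots,\psi_j)$ be a weak$^*$ cluster point of these $j$-tuples, and let $W=\bigcap_a\ker\psi_a\subset Y$. For $y\in W$ we have $\liminf_k\dist(y,Y\cap Y_k)=0$. By (ii), each $y\in W$ thus satisfies $\dist(y,A_k)<\delta/2$ for infinitely many $k$.

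By (iii), no nonzero linear functional on $Y/W$ is bounded above on the image of $\bigcup_{k\ge k_0}A_k$. The convex hull of this image is therefore the whole space $Y/W$, whose dimension is at most $j$. Each $A_k$ is convex and contains $0$. By Carath\'eodory's theorem, $v$ is congruent modulo $W$ to a sum of at most $j+1$ vectors from different sets $A_k$ with $k\ge k_0$. Approximating the remainder, which lies in $W$, by an element of one more $A_k$, we obtain \eqref{decomp}.

Take $k_0$ so large that (i), with $n=\dim E+\dim G+3(j+2)$, and (ii) hold for all $k\ge k_0$. For $a=1,\dots,r$ in turn, apply (i) with $k=k_a$ to the subspaces
$$
E+\spn\{v_1,\dots,v_r,y_1,\dots,y_{a-1}\},\qquad G+Y_{k_a}^\perp+\spn\{f_1,\dots,f_{a-1}\},
$$
and call the resulting pair $(y_a,f_a)$. Put $w_a=v_a+L_{k_a}^{-\eta}y_a$. Then $w_a\in G_\perp$, $f_a\in E^\perp$, and $f_a(w_b)=0$ for $a\ne b$. Since $y_a\in Y_{k_a}$,
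$$
\|w_a\|_{k_a}\le2L_{k_a}^{\lambda+\eta},\qquad \|f_a\|_{k_a}\le1,\qquad f_a(w_a)\ge L_{k_a}^{\lambda-2\eta}.
$$

We may also assume that, for $k\ge k_0$, we have $L_k^\eta\ge2$, $(j+2)L_k^{-\eta}<\delta/2$ and $I_k\cap J=\varnothing$. Then Lemma~\ref{blocks} applies to the pairs $(w_a,f_a/f_a(w_a))$, and $\|v-\sum w_a\|<\delta$ by \eqref{decomp}. This proves Proposition~\ref{key} and Theorem~\ref{main}.

\section{Proof of Theorem 2}

We use the classical facts that containing the spaces $\ell^1_N$ uniformly is equivalent to containing them almost isometrically, and that this property passes to the dual space and to quotients by finite-dimensional subspaces (see \cite{Gie66}). By Proposition~\ref{assembly}, it suffices to show that $\{0\}$ is admissible for $Z$ in case (a), and in case (b) when $Z$ contains the spaces $\ell^1_N$ uniformly.

Fix $E,G,v,\delta,J$. We may assume that $\|v\|=1$. Put $F=E+\R v$. Let $I\subset\mathbb N\setminus J$ be a finite set on which $\eps_i>0$. We will find biorthogonal vectors $h_i\in G_\perp$ and functionals $g_i\in F^\perp$, $i\in I$, such that
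\begin{equation}\label{hg}
\|h_i\|\le1+\eps_i/8,\qquad\|g_i\|\le1+\eps_i/4,\qquad\Big\|\sum_{i\in I}c_ih_i\Big\|\le3,
\end{equation}
where $c_i=\sqrt{\eps_i}$ in case (a) and $c_i=1$ in case (b). Then $z_i=h_i+\eps_iv/8$ and $z_i^*=g_i$ are biorthogonal and satisfy \eqref{step}. Considering the sum $\sum c_iz_i$, we get
$$
\dist(v,\spn\{z_i\})\le24\Big(\sum_{i\in I}c_i\eps_i\Big)^{-1}.
$$
In both cases $I$ can be chosen to make this less than $\delta$.

\subsection{Case (a)}
In the Euclidean space with orthonormal basis $\{e_0\}\cup\{e_i\}_{i\in I}$, put $b_i=e_i+\frac12\sqrt{\eps_i}\,e_0$. Let $Q$ be the orthogonal projection onto $\spn\{b_i\}$, and let $a_i=Qe_i$. Then $\langle a_i,b_l\rangle=\delta_{il}$, $|a_i|\le1$ and $|b_i|\le1+\eps_i/8$. The vector $\sum\sqrt{\eps_i}\,e_i-2e_0$ is orthogonal to every $b_l$. Hence $\sum\sqrt{\eps_i}\,a_i=2Qe_0$ has norm at most $2$.

Take $T$ from Lemma~\ref{type} with $Y=G_\perp$. Set $h_i=Ta_i$, and let $g_i$ be a norm-preserving extension of the functional $w+Th\mapsto\langle h,b_i\rangle$, where $w\in F$. Since $\|w+Th\|\ge(1+\gamma)^{-1}|h|$, we obtain \eqref{hg} for small $\gamma$.

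\subsection{Case (b)}
Enlarging $I$, assume that $N=\#I$ is a power of $2$. For each $\gamma>0$ there is a linear map $T:\ell^1_N\to G_\perp$ with
$$
\|Th\|\le(1+\gamma)\|h\|_1,\qquad \|w+Th\|\ge(1+\gamma)^{-1}\|h\|_1\quad(w\in F).
$$
Indeed, lift a very long almost isometric $\ell^1$-basis of $Z/F$ to vectors in $Z$ of norm close to $1$. By compactness, some $2N$ of these vectors, say $y_1,\dots,y_{2N}$, have nearly equal restrictions to $G$. The vectors $(y_{2i}-y_{2i-1})/2$ are then close to $G_\perp$, and a small perturbation gives $T$.

Let $b_i$ be the rows of the Sylvester--Hadamard matrix of order $N$, and let $a_i=b_i/N$. Then $\langle a_i,b_l\rangle=\delta_{il}$, $\|a_i\|_1=\|b_i\|_\infty=1$ and $\|\sum a_i\|_1=1$. Defining $h_i$ and $g_i$ as in case (a), we obtain \eqref{hg}. Theorem~\ref{all} is proved.

\section{Proof of Theorem 3}

\subsection{The norm}
Consider the Hilbert space $H=\R v\oplus L^2(-1,1)$ with norm $|\cdot|$, where $|v|=1$. Let $P$ be the orthogonal projection onto $L^2(-1,1)$, and let $M$ be multiplication by $t$ on this subspace. For a small absolute constant $\eta\in(0,1/10]$, to be chosen at the end, put $w(t)=\eta(1-t^2)$. Define a self-adjoint operator $A$ by
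$$
Av=w,\qquad Ay=My+\langle y,w\rangle v\quad(y\in L^2(-1,1)).
$$
Its norm is at most $2$. For $x\neq0$ set
$$
\phi(x)=\frac{\langle x,v\rangle^4\langle Ax,x\rangle}{|x|^6},\qquad \|x\|=|x|\,e^{\kappa\phi(x)},
$$
where $0<\kappa\le1/48$, and put $\|0\|=0$. The function $\phi$ is even and homogeneous of degree $0$, and its first two derivatives are bounded on the unit sphere. Hence the Hessian of $\frac12\|x\|^2$ is $I+O(\kappa)$ uniformly for $x\ne0$. For small $\kappa$, therefore, $\|\cdot\|$ is a norm which is $(1+\delta)$-equivalent to $|\cdot|$.

Suppose that $\{(x_i,x_i^*)\}$ is a complete biorthogonal system with $\|x_i\|\,\|x_i^*\|=1$. Rescale it so that $|x_i|=1$, and write
$$
c_i=\langle x_i,v\rangle,\qquad y_i=Px_i,\qquad a_i=\langle Ax_i,x_i\rangle.
$$
The norm is smooth, so $x_i^*$ is the gradient of $\log\|\cdot\|$ at $x_i$. That is, $x_i^*=x_i+\kappa g_i$, where
\begin{equation}\label{grad}
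g_i=4c_i^3a_iv+2c_i^4Ax_i-6c_i^4a_ix_i,\qquad |g_i|\le24|c_i|^3.
\end{equation}
Biorthogonality means that
\begin{equation}\label{gram}
\langle x_i,x_j\rangle=\delta_{ij}-\kappa\langle g_i,x_j\rangle.
\end{equation}

\subsection{A commutator equation}
For a finite set $J$, let $\beta$ be the best constant in the inequality $\sum_{j\in J}\langle x,x_j\rangle^2\le\beta|x|^2$. It equals the norm of the Gram matrix of $\{x_j\}_{j\in J}$. We have $\sum_Jc_j^2\le\beta$, so by \eqref{grad} the matrix $(\langle g_i,x_j\rangle)_{i,j\in J}$ has Hilbert--Schmidt norm at most $24\beta$. Now \eqref{gram} gives $\beta\le1+24\kappa\beta$, whence $\beta\le2$. Consequently,
\begin{equation}\label{bessel}
\sum_i\langle x,x_i\rangle^2\le2|x|^2\quad(x\in H),\qquad \sum_ic_i^2\le2,\qquad\sum_i|g_i|<\infty.
\end{equation}

Write $(a\otimes b)x=\langle x,b\rangle a$. By \eqref{bessel}, the operator $\sum x_i\otimes x_i+\kappa\sum x_i\otimes g_i$ is well defined and bounded. It fixes each $x_j$, so by completeness it is the identity. It follows that $\sum g_i\otimes x_i$ is self-adjoint. By \eqref{grad}, this means that
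\begin{equation}\label{comm}
AD-DA=u\otimes v-v\otimes u,
\end{equation}
where $D=\sum c_i^4\,x_i\otimes x_i$ and $u=2\sum c_i^3a_ix_i$.

The blocks of $D$ with respect to the decomposition of $H$ are
$$
d=\sum c_i^6,\qquad z=\sum c_i^5y_i,\qquad K=\sum c_i^4\,y_i\otimes y_i.
$$
Here $d>0$ by completeness, and $d\le2$. Compressing \eqref{comm} to $L^2(-1,1)$, we get
\begin{equation}\label{eq1}
MK-KM=z\otimes w-w\otimes z.
\end{equation}
Applying \eqref{comm} to $v$ and then applying $P$, we get
\begin{equation}\label{eq2}
dw+Mz=Kw+Pu.
\end{equation}

\subsection{A differential inequality}
We show that \eqref{eq1} implies
\begin{equation}\label{small}
|z(t)|\le2\eta d\ \text{ a.e.},\qquad \sigma:=\sum c_i^4|y_i|^2\le8\eta^2d.
\end{equation}
Let $\xi(t)=(c_i^2y_i(t)/w(t))_i$. Since $\int w^2|\xi|^2=\sigma<\infty$, this is a locally square integrable function on $(-1,1)$ with values in $\ell^2$. Put $h=z/w$. Then $h(t)=\sum c_i^3\xi_i(t)$, and so $h^2\le d|\xi|^2$.

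The operator $K$ has the kernel $w(s)w(t)\langle\xi(s),\xi(t)\rangle$. Thus \eqref{eq1} says that the Loewner kernel of $h$ is
$$
\frac{h(s)-h(t)}{s-t}=\langle\xi(s),\xi(t)\rangle\qquad\text{for a.e. }(s,t).
$$
For almost every $r$ we may put $s=t+r$ and integrate in $t$ against a smooth compactly supported function. Letting $r\to0$ and using the continuity of translations in $L^2$, we find that $h'=|\xi|^2$ in the sense of distributions. So $h$ has a locally absolutely continuous non-decreasing representative, and
$$
h'\ge h^2/d\qquad\text{a.e. on }(-1,1).
$$

If $h(t_0)>0$, integrating $-(1/h)'\ge1/d$ over $[t_0,1)$ gives $h(t_0)\le d/(1-t_0)$. Similarly, $h(t_0)\ge-d/(1+t_0)$. Hence $|h(t)|\le d/(1-|t|)$, which is enough for the first estimate in \eqref{small}. In particular, $w^2h=wz$ tends to $0$ at $\pm1$. Integration by parts now gives the second estimate:
$$
\sigma=\int_{-1}^1w^2h'=-2\int_{-1}^1w'z\le4\eta d\int_{-1}^12\eta|t|\,dt=8\eta^2d.
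$$

\subsection{The contradiction}
All implied constants below are absolute. By \eqref{small}, $\sum c_i^4|y_i|^2\le8\eta^2\sum c_i^6$. Therefore some index, say $i=1$, satisfies $|y_1|^2\le8\eta^2c_1^2$. Thus $|y_1|\le3\eta$ and $c_1^2\ge0.91$. In particular, $|c_1|\ge3/4$ and $d\ge1/2$.

For $j\ne1$, formulas \eqref{grad} and \eqref{gram} give $|\langle x_j,x_1\rangle|\le\kappa|g_j|\le|c_j|/2$. Since $c_1c_j=\langle x_1,x_j\rangle-\langle y_1,x_j\rangle$, it follows that $|c_j|\le4|\langle y_1,x_j\rangle|$. By \eqref{bessel},
$$
\sum_{j\ne1}c_j^2\le32|y_1|^2=O(\eta^2).
$$
Also, $a_1=\langle My_1,y_1\rangle+2c_1\langle w,y_1\rangle=O(\eta^2)$. Hence
$$
|Pu|\le2|a_1|\,|y_1|+4\sum_{j\ne1}|c_j|^3=O(\eta^3),\qquad |Kw|\le\sigma|w|=O(\eta^3).
$$
So the right-hand side of \eqref{eq2} has norm $O(\eta^3)$.

On the other hand, by \eqref{small}, for almost every $t\in[-1/4,1/4]$ we have
$$
d\,w(t)+tz(t)\ge\eta d\Big(\frac{15}{16}-\frac12\Big)\ge\frac{7\eta}{32}.
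$$
The left-hand side of \eqref{eq2} therefore has norm at least $7\eta/(32\sqrt2)$. For sufficiently small $\eta$ this is a contradiction, and Theorem~\ref{noAuerbach} is proved.

\end{document}
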